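# Breaking the 3.59 barrier for the minimum latency problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The minimum latency (traveling repairman) problem asks for a path from a depot that minimizes the sum of the clients' arrival times. The best known approximation ratio for general metrics has been 3.59 since 2003. We give a deterministic polynomial-time 3.48-approximation, which also allows arbitrary client weights. Like earlier algorithms, ours concatenates partial solutions with geometrically growing budgets. We compare these solutions with overlapping time windows of the optimal path, which are shorter than its prefixes. Independent rounding across the budgets recovers the coverage lost by shortening them.

## 1. Introduction

An instance of the *minimum latency problem* (MLP) consists of a metric on $V\cup\{r\}$ and weights $w_v\ge0$ on the $n$ clients $V$. A solution is a path that starts at $r$ and visits every client. Its latency is $\sum_v w_vC_v$, where $C_v$ is the distance traveled before reaching $v$. We write $\mathrm{OPT}$ for the minimum latency.

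### Previous results

Blum et al. [3] gave a 144-approximation. Goemans and Kleinberg [9] improved the ratio to 21.55, and later work reduced it to about 7.18 (see [1]). In 2003, Chaudhuri, Godfrey, Rao and Talwar [7] obtained the ratio $\mu\approx3.5911$, where $\mu\ln\mu=\mu+1$. Post and Swamy [14] essentially matched this ratio by linear programming. In July 2026, Griesbach, Hommelsheim and Klimm [11] still reported it as the best known ratio for general metrics with unit weights.

Approximation schemes are known for special metrics, including trees and Euclidean spaces of fixed dimension [15, 16]. The question of beating 3.59 in general metrics is raised explicitly by Sitters [15]. We answer it.

### The new result

**Theorem 1.** For every fixed $\varepsilon>0$, weighted MLP in general metrics has a deterministic polynomial-time algorithm with approximation ratio
$$\frac{619}{162\ln 3}+\varepsilon=3.4780\ldots+\varepsilon .$$
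In particular, it has a polynomial-time 3.48-approximation.

The exponent of the running time depends on $\varepsilon$, and we make no attempt to optimize it.

### Approach and credits

Our starting point is the IterativeOrdering framework of Gupta, Moondra and Singh [13], which abstracts the method of [3]. It rests on two facts. Each *prefix* of an optimal solution is a cheap partial solution. Partial solutions with geometrically growing budgets can be *composed* at bounded cost.

We extend this framework from prefixes to windows. With thresholds $t_j=\theta3^j$, round $j$ competes with the part of the optimal path traveled during one of
$$[0,t_j],\qquad [t_{j-3},t_j],\qquad [t_{j-2},t_j].$$
The last two windows need smaller budgets, but they create two difficulties.

1. A window may be far from the depot. Lemma 3 shows that composition costs no more than usual, provided that consecutive trees share a point.
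2. We know only fractionally which client belongs to which window, so a short window forfeits a client's earlier fractional coverage. However, that coverage has already been offered in earlier, independent rounds. Lemma 4 shows that, for a suitable mixture of five schedules, this repetition pays for the entire loss.

The use of overlapping windows and Lemma 4 are the main new ingredients. We also use several known techniques:

- random offsets and tour reversal [9];
- comparing trees with paths [7];
- configuration LPs for latency, rounded independently across time scales [6, 14];
- solving an LP through an approximate dual oracle [5];
- grouping time scales into constant-size epochs [15].

Apart from textbook facts about linear programming and spanning trees, everything we use is proved below.

## 2. Two tools

Clients of weight zero can be appended at the end, and coincident points can be merged. After scaling, all weights and all distances between distinct points are therefore positive integers. Thus
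$$1\le W:=w(V)\le\mathrm{OPT}.$$

The map $v\mapsto(d(v,u))_{u\in V\cup\{r\}}$ embeds the metric isometrically in $(\mathbb R^{n+1},\|\cdot\|_\infty)$. We allow walks and trees to use any rational points of this space. Shortcutting a walk to the clients increases no arrival time. We write $c(\cdot)$ for length, and identify a tree with its vertex set when convenient.

**Lemma 2 (budgeted trees).** Fix a rational $\eta\in(0,1]$. Suppose we are given a finite set $X$ of rational points, rational prizes $\pi\ge0$ on $X$, and a rational $L>0$. In polynomial time we can find a tree $T$ such that $c(T)\le(1+\eta)L$ and
$$\pi(T)\ge\pi(P)\quad\text{for every path $P$ on $X$ with }c(P)\le L .$$
Points outside $X$ have prize zero.

For unit prizes, a statement of this kind goes back to [7] and is used in work on orienteering [4]. We need arbitrary prizes. In addition, [11] points out subtleties in obtaining such trees for every target size. We therefore give a full proof in Section 6.

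**Lemma 3 (composition without a common root).** Let $T_0,\dots,T_M$ be trees that together contain all clients. Let $p_{-1}=r,p_0,\dots,p_M$ be points with $p_{j-1},p_j\in T_j$. Put $U_{-1}=W$ and $U_j=w\big(V\setminus(T_0\cup\dots\cup T_j)\big)$. In polynomial time we can find a solution of latency at most
$$\sum_{j=0}^M c(T_j)\,(U_{j-1}+U_j).$$

*Proof.* Fix $j$. Let $c=c(T_j)$, and let $D$ be the length of the path from $p_{j-1}$ to $p_j$ in $T_j$. Consider two walks from $p_{j-1}$ to $p_j$.

- The first walk, $Q$, traverses this path once and every other edge of $T_j$ twice. Its length is $2c-D$.
- The second follows the path to $p_j$, follows $Q$ backwards, and then follows the path to $p_j$ again. Its length is $2c+D$.

The average length is $2c$. If $Q$ visits a vertex at time $s$, the second walk visits it at time $D+(2c-D-s)=2c-s$. So every vertex of $T_j$ has average first-visit time at most $c$.

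In round $j$, charge each client that first appears in $T_j$ for the time until it is visited. Charge each client outside $T_0\cup\dots\cup T_j$ for the whole walk. The average weighted charge of the two walks is at most
$$c\,(U_{j-1}-U_j)+2c\,U_j=c\,(U_{j-1}+U_j).$$
Choose the better walk in each round and concatenate the chosen walks. ∎

## 3. The window inequality

Fix $\theta>0$ and put $t_j=\theta3^j$ and $t_{-\infty}=0$. A *schedule* assigns a depth $k_j\in\{2,3,\infty\}$ to every integer $j$. The window of round $j$ is $[t_{j-k_j},t_j]$, and its length is
$$\ell_j=t_j(1-3^{-k_j}).$$

We use the following random schedule.

- **Pattern A**, with probability $13/20$: repeat $(\infty,2)$ periodically.
- **Pattern B**, with probability $7/20$: repeat $(\infty,3,3)$ periodically.

In both cases the phase is uniformly random, so there are five possible schedules. Put
$$\Omega=\frac{619}{162}=3.8209\ldots$$

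In the next lemma, $y_j$ represents the fraction of a client served by time $t_j$ in an LP solution. The quantity $u_j$ bounds the probability that independent rounds up to $j$ all miss that client.

**Lemma 4.** Let $0\le y_a\le\dots\le y_b\le1$. Set $y_j=0$ for $j<a$, including $j=-\infty$. Define
$$q_j=1-y_j,\qquad u_j=\prod_{i=a}^j\big(1-y_i+y_{i-k_i}\big).$$
For the random schedule above,
$$\mathbb E\sum_{j=a}^b(\ell_j+\ell_{j+1})\,u_j\;\le\;\Omega\sum_{j=a}^b t_jq_j .$$

If every window were a prefix, the corresponding constant would be 4.

*Proof.* Put $u_{a-1}=1$ and $m_i=q_iu_{i-1}$. Every depth is at least 2, so for every schedule
$$m_i\le q_i\exp\Big(-\sum_{j=a}^{i-1}(y_j-y_{j-2})\Big)=q_i\,e^{-y_{i-1}-y_{i-2}}. \tag{1}$$

We have $u_a=m_a$ and $u_j=m_j+y_{j-k_j}u_{j-1}$. Unrolling gives
$$u_j=\sum_{i=a}^j m_i\prod_{h=i+1}^j y_{h-k_h}.$$
Let $\omega_j=(\ell_j+\ell_{j+1})/t_j$. Then
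$$\sum_{j=a}^b(\ell_j+\ell_{j+1})u_j=\sum_{i=a}^b t_im_i(\omega_i+\kappa_i),
\qquad
\kappa_i=\sum_{j=i+1}^b3^{j-i}\omega_j\prod_{h=i+1}^j y_{h-k_h}. \tag{2}$$

A product in $\kappa_i$ vanishes as soon as it includes an index of depth $\infty$. Hence at most two terms survive. Fix $i$ and write $x=y_{i-1}$ and $x'=y_{i-2}$. The five cases are as follows.

| Position of $i$ | Probability | $\omega_i$ | Upper bound on $\kappa_i$ |
|---|---|---|---|
| A, depth $\infty$ | $13/40$ | $99/27$ | $\frac{35}{3}x$ |
| A, depth 2 | $13/40$ | $105/27$ | $0$ |
| B, depth $\infty$ | $7/60$ | $105/27$ | $\frac{104}{9}x'+\frac{107}{3}xx'$ |
| B, first depth 3 | $7/60$ | $104/27$ | $\frac{107}{9}x'$ |
| B, second depth 3 | $7/60$ | $107/27$ | $0$ |

The table gives
$$\mathbb E\,\omega_i=\frac{13}{40}\cdot\frac{204}{27}+\frac7{60}\cdot\frac{316}{27}=\Omega$$
and
$$\mathbb E\,\kappa_i\le\frac{91}{24}x+\frac{1477}{540}x'+\frac{749}{180}xx'\le\Omega\,(x+x'+2xx').$$
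Since $2xx'\le(x+x')^2/2$, it follows that
$$\mathbb E(\omega_i+\kappa_i)\le\Omega\, e^{x+x'}.$$
The bound (1) does not depend on the schedule. Substituting it into (2) and taking expectations proves the lemma. ∎

## 4. The algorithm for one epoch

Fix a large integer $K$ and put $\varepsilon=1/K$. Let $\theta$ be rational.

For the analysis, fix an optimal path with arrival times $\tau_v$. Let $o(t)$ be its position at time $t$, moving at unit speed along straight segments and stopping at the last client. Define
$$R_j=w(\{v:\tau_v>t_j\}).$$

An *epoch* is a set $I=\{a,\dots,b\}$ of at most $K$ consecutive round indices.

### 4.1 Plans

A *slot* of $I$ is a pair $\sigma=(j,k)$ of one of the following forms:

- $j\in I$ and $k=\infty$;
- $a+3\le j\le b-1$ and $k\in\{2,3\}$.

Its budget is $L_\sigma=t_j-t_{j-k}$. Thus the first three rounds and the last round of an epoch always use prefixes.

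A *junction sequence* consists of points $p_{a-1},\dots,p_b$ with $p_{a-1}=p_b=r$. Given such a sequence, a tree is *admissible* for $\sigma=(j,k)$ if it contains $p_{j-1}$ and $p_j$ and has length at most $(1+\varepsilon)L_\sigma$.

A *plan* consists of a junction sequence and, for each $j\in I$, one slot $(j,k)$ with an admissible tree $T_j$. Write $L_j$ for the budget of the chosen slot, and put $L_{b+1}=t_{b+1}$. The cost of the plan is
$$\Phi=\sum_{j=a}^b(L_j+L_{j+1})\;w\big(V\setminus(T_a\cup\dots\cup T_j)\big).$$

To account for the ends of the epoch, define
$$\partial I=\{a,b-3,b-2\}\cap I,\qquad g_j=\big(\Omega+12\cdot\mathbf 1[j\in\partial I]\big)t_j,\qquad \Lambda_I=\sum_{j\in I}g_jR_j .$$

**Proposition 5.** For fixed $K$ and any rational $\xi>0$, we can find a plan of cost at most $\Lambda_I+\xi$ in polynomial time.

The rest of this section proves the proposition.

### 4.2 Guessing the junctions

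Call a junction sequence *correct* if $p_j\in o([t_{j-1},t_j])$ for every $a\le j<b$.

For each $j$, there is an explicit list of $O(n^2)$ points containing a correct choice. If $o$ is at a point of $V\cup\{r\}$ at some time in $[t_{j-1},t_j]$, take that point. Otherwise $o$ spends the whole interval on one segment from $u$ to $v$, having left $u$ before time $t_{j-1}$. Take the point of that segment at distance $t_{j-1}$ from $u$. It is reached during $[t_{j-1},2t_{j-1}]$.

We try all $n^{O(K)}$ sequences from these lists and keep the cheapest plan found. Sequences for which the procedure below produces no plan are discarded. From now on, assume that the sequence is correct.

For every slot $\sigma=(j,k)$, the walk
$$P_\sigma=o([t_{j-k},t_j])$$
has length at most $L_\sigma$ and contains $p_{j-1}$ and $p_j$. Therefore, for any client prizes $\pi\ge0$, we can find an admissible tree $T$ with
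$$\pi(T)\ge\pi(P_\sigma). \tag{3}$$
To do so, give the two junctions an additional prize larger than $\pi(V)$, and apply Lemma 2 with $\eta=\varepsilon$ and $L=L_\sigma$. The additional prize forces both junctions into the tree.

### 4.3 A linear program

We assign clients fractionally to *labels* $i\in\{a,\dots,b+1\}$. The true label $i_v^*$ of $v$ is the least $i\in I$ with $\tau_v\le t_i$, or $b+1$ if there is no such $i$. Put
$$G_i=\sum_{j=a}^{i-1}g_j,\qquad J_{(j,k)}=\{i\in I:j-k<i\le j\}.$$
Then
$$\sum_v w_vG_{i_v^*}=\Lambda_I,\qquad\text{and}\qquad i_v^*\in J_\sigma\ \Longrightarrow\ v\in P_\sigma. \tag{4}$$
For finite $k$, the implication uses $j-k\ge a$, which holds by the definition of a slot.

Given a nonempty pool $\mathcal T_\sigma$ of admissible trees for each slot, consider the LP
$$
\begin{aligned}
\min\quad&\sum_{v,i}w_vG_i\,z_{v,i}\\
\text{subject to}\quad&\sum_i z_{v,i}=1&&\text{for all }v,\\
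&\sum_{T\in\mathcal T_\sigma}x_{\sigma,T}=1&&\text{for all }\sigma,\\
&\sum_{T\in\mathcal T_\sigma:\,v\in T}x_{\sigma,T}\ \ge\ \sum_{i\in J_\sigma}z_{v,i}&&\text{for all }\sigma,v,\\
&x,z\ge0.
\end{aligned}
$$
It is feasible, since every client can take label $b+1$.

**Claim.** In polynomial time we can find pools for which the LP has value at most $\Lambda_I+\xi$.

*Proof.* The dual maximizes $\sum_v\alpha_v-\sum_\sigma\beta_\sigma$ subject to $\pi\ge0$ and
$$\alpha_v\le w_vG_i+\sum_{\sigma:\,i\in J_\sigma}\pi_{\sigma,v}\quad\text{for all }v,i, \tag{5}$$
$$\beta_\sigma\ge\pi_\sigma(T)\quad\text{for all }\sigma\text{ and }T\in\mathcal T_\sigma. \tag{6}$$

For a target $\Lambda$, add the constraint that the dual objective is at least $\Lambda$. Run the ellipsoid method on this system, with (6) ranging over all admissible trees. At a query point, first check the explicit constraints. If they hold, apply (3) to each $\pi_\sigma$ and check (6) for the resulting trees. If no violation is found, stop and declare failure.

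At a failure, $\beta_\sigma\ge\pi_\sigma(P_\sigma)$ for every $\sigma$. Sum (5) at the true labels and use (4):
$$\sum_v\alpha_v\le\Lambda_I+\sum_\sigma\pi_\sigma(P_\sigma)\le\Lambda_I+\sum_\sigma\beta_\sigma .$$
Thus failure implies $\Lambda\le\Lambda_I$.

If there is no failure, the ellipsoid method stops after polynomially many queries, and the constraints it has seen are infeasible [12]. Put the generated trees in the pools. Also put the segment $p_{j-1}p_j$ in the pool of each slot $(j,k)$, so that no pool is empty. By duality, the resulting LP has value less than $\Lambda$.

Now bisect, starting with lower end $0$ and upper end $WG_{b+1}+1>\Lambda_I$. Move the lower end after a failure and the upper end after a success. The lower end always remains at most $\Lambda_I$, and the upper end is always a successful target. Stop when they differ by at most $\xi$. ∎

### 4.4 Rounding

Let $(x,z)$ be optimal for these pools. Draw the random schedule $(k_j)$ of Section 3. In round $j\in I$, use the slot $(j,k_j)$ if it exists, and use $(j,\infty)$ otherwise. Draw $T_j$ from the distribution $x_{\sigma,\cdot}$ of that slot, independently for different rounds. This gives a random plan.

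Fix a client $v$ and put $y_j=\sum_{i\le j}z_{v,i}$. Define $q_j$ and $u_j$ as in Lemma 4. Conditional on the schedule, let $\hat u_j$ be the probability that $v\notin T_a\cup\dots\cup T_j$.

By the covering constraints, round $j$ misses $v$ with probability at most $1-y_j+y_{j-k_j}$. If the round uses depth $\infty$, this probability is at most $q_j$. Round $a$ uses depth $\infty$, and so does at least one of any three consecutive rounds. Hence
$$\hat u_j\le u_j\qquad\text{and}\qquad \hat u_j\le q_{\max(a,j-2)}. \tag{7}$$

The budget $L_j$ can exceed $\ell_j$ only for $j\in\{a,a+1,a+2,b,b+1\}$, and then by at most $t_j/9$. So, for $j\in I$, the sum $L_j+L_{j+1}$ exceeds $\ell_j+\ell_{j+1}$ by at most $4t_j/9$, and only if $j\le a+2$ or $j\ge b-1$.

For such a $j$, the index $i=\max(a,j-2)$ lies in $\partial I$ and satisfies $t_j\le9t_i$. Each $i$ arises from at most three values of $j$. Therefore (7) gives
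$$\sum_{j\in I}(L_j+L_{j+1})\hat u_j\le\sum_{j\in I}(\ell_j+\ell_{j+1})u_j+12\sum_{i\in\partial I}t_iq_i .$$
By Lemma 4, the expectation of the right side is at most
$$\sum_{j\in I}g_jq_j=\sum_iG_iz_{v,i}.$$

Multiplying by $w_v$ and summing over the clients gives $\mathbb E\,\Phi\le\Lambda_I+\xi$. There are at most $K$ rounds, and the pools have polynomial size. We can therefore enumerate all plans built from the pools and take the cheapest. This proves Proposition 5. ∎

## 5. Proof of Theorem 1

Let $\Delta$ be the largest input distance. Let $N$ be the least integer with $\varepsilon3^{N-3}\ge n\Delta$. It is polynomial in the input size.

**The algorithm.** For every
$$\theta\in\{i\varepsilon^2:i=K,\dots,3K\}\qquad\text{and}\qquad h\in\{0,\dots,K-1\},$$
do the following.

1. Partition $\{0,\dots,N\}$ into epochs, starting a new epoch at $0$ and at every index congruent to $h$ modulo $K$.
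2. Compute a plan for each epoch by Proposition 5, with $\xi=\varepsilon/(N+1)$.
3. Let $T_{N+1}$ be the star joining $r$ to all clients, and put $p_{N+1}=r$.
4. Apply Lemma 3 to $T_0,\dots,T_{N+1}$.

Return the best solution found. For fixed $K$, this is a deterministic polynomial-time algorithm.

**The cost for given $\theta$ and $h$.** Every epoch starts and ends at $r$, so Lemma 3 applies. The first round of each epoch has depth $\infty$, and $c(T_{N+1})\le n\Delta\le t_{N+1}$. Thus the convention $L_{b+1}=t_{b+1}$ gives a valid budget for the round following each epoch.

Since $U_{N+1}=0$, the latency is at most
$$(1+\varepsilon)\Big(t_0W+\sum_{j=0}^N(L_j+L_{j+1})U_j\Big).$$
A client missed by all trees up to round $j$ is in particular missed by those in the epoch of $j$. The sum above is therefore at most the total cost of the plans. Hence
$$\mathrm{ALG}\le(1+\varepsilon)\Big(t_0W+\sum_I\Lambda_I+\varepsilon\Big). \tag{8}$$

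**Choosing $\theta$.** Put
$$S(\theta)=\sum_{j\ge0}t_jR_j=\sum_vw_v\sum_{j\ge0:\ t_j<\tau_v}t_j .$$
If $\theta=\varepsilon3^Z$ with $Z$ uniform on $[0,1]$, then
$$\mathbb E\,S(\theta)=\sum_vw_v\int_0^\infty\varepsilon3^s\,\mathbf 1[\varepsilon3^s<\tau_v]\,ds\le\frac{\mathrm{OPT}}{\ln3}.$$
Rounding $\theta$ up to a multiple of $\varepsilon^2$ increases each $t_j$ by a factor of at most $1+\varepsilon$ and increases no $R_j$. Some enumerated $\theta$ therefore satisfies
$$S:=S(\theta)\le(1+\varepsilon)\frac{\mathrm{OPT}}{\ln3}.$$
Fix this $\theta$.

**Choosing $h$.** We have $R_j=0$ for $j\ge N-3$. An index $j$ with $0<j<N-3$ belongs to some $\partial I$ only if $h$ is congruent to $j$, $j+3$ or $j+4$. For uniformly random $h$, this has probability at most $3\varepsilon$. Hence some $h$ satisfies
$$\sum_I\Lambda_I\le(\Omega+36\varepsilon)S+12t_0W.$$

Finally, $t_0W\le3\varepsilon\,\mathrm{OPT}$ and $\mathrm{OPT}\ge1$. Substituting into (8),
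$$\frac{\mathrm{ALG}}{\mathrm{OPT}}\le(1+\varepsilon)\left(\frac{(1+\varepsilon)(\Omega+36\varepsilon)}{\ln3}+40\varepsilon\right)=\frac{619}{162\ln3}+O(\varepsilon).$$
Taking $K$ large enough proves Theorem 1, given Lemma 2. ∎

## 6. Proof of Lemma 2

The proof combines moat growing [10], the comparison of trees with paths [7], interpolation at a critical multiplier [8], and guessing points of the optimum [2]. It does not assume that the trees vary monotonically with the multiplier. Notation in this section is independent of Sections 3–5.

Let $P$ be a maximum-prize path on $X$ of length at most $L$. Put
$$\zeta=\eta^2/26,\qquad\delta=\zeta L .$$

### Step 1: guessing a net

Subdivide each segment of length at most $L$ between points of $X$ into $\lceil1/\zeta\rceil$ equal parts. Add the new points to $X$ with prize zero. Now $P$ is a walk whose steps have length at most $\delta$.

Start at the first point of $P$. Repeatedly mark the current point and advance to the last point within distance $\delta$ along the walk, until the end is marked. Any two consecutive advances cover more than $\delta$. So the marked set $G$ has size at most $2/\zeta+2$.

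We try all sets of at most this size. Among the resulting trees of length at most $(1+\eta)L$, we return one of maximum prize. It suffices to analyze the correct guess $G$.

Delete all points farther than $\delta$ from $G$, and shortcut repeated points of $P$. Then $P$ is a path on the remaining set $X$, contains $G$, and has length at most $L$.

Let $H$ be the graph on $X$ whose edges are the pairs at distance at most $\delta$ with at least one end in $G$. By construction,
$$H[Z]\text{ is connected whenever }G\subseteq Z\subseteq X. \tag{9}$$

For $\lambda\ge0$, call a tree $T$ with $G\subseteq T\subseteq X$ *$\lambda$-good* if
$$c(T)-\lambda\pi(T)\le L-\lambda\pi(P). \tag{10}$$

### Step 2: moat growing

Fix $\lambda\ge0$. We maintain numbers $y_S\ge0$ for $S\subseteq X$.

The *load* of an edge is the sum of $y_S$ over the sets containing exactly one of its ends. An edge is *tight* if its load equals its length. The *slack* of a set $S$ is infinite if $S$ meets $G$, and otherwise is
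$$\lambda\pi(S)-2\sum_{R\subseteq S}y_R .$$

A *run* starts with $y=0$ and the empty forest on $X$. It ends as soon as the forest is a spanning tree. Each of its finitely many steps does the following.

1. Declare some components of the forest *active*, including all those of positive slack.
2. Raise $y_S$ at unit rate for every active component $S$, for some nonnegative duration.
3. Optionally add a tight edge joining two components.

Throughout, no load may exceed the length of its edge, and no component may have negative slack. Slacks add when components merge.

The *greedy run* activates exactly the components of positive slack. It adds a tight edge between components whenever one exists. Otherwise it grows until an edge becomes tight or a slack reaches zero. It has $O(|X|)$ steps.

**Fact A.** *All runs for the same $\lambda$ have the same final vector $y$ and the same total duration $\tau$. Moreover, $\tau\le\delta$.*

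*Proof.* Consider a moment from which growth continues for a positive time. An active component has positive slack, is connected by tight edges, and has no tight edge leaving it. It is therefore a component of the graph of tight edges. Every other component of that graph is a union of inactive forest components, and so has slack zero.

Thus the active sets are exactly the components of the tight graph that have positive slack. They are determined by the current $y$. Growth ends exactly when the tight graph becomes connected. Induction over the step boundaries of two runs now shows that their vectors agree at all times.

Just before the last edge is added, some edge of $H$ joins two components, by (9). The component containing its end in $G$ has always been active. Its load is therefore at least $\tau$, so $\tau\le\delta$. ∎

The family $\mathcal L=\{S:y_S>0\}$ is laminar. Call a spanning tree of $X$ *compatible* if all its edges are tight and every $S\in\mathcal L$ induces a connected subgraph of it. The final tree of every run is compatible.

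Each point lies in sets of total $y$-value at most $\tau$. Hence every tight edge has length at most $2\delta$.

**Fact B.** *Any two compatible trees are linked by a sequence of compatible trees in which consecutive trees differ by one edge exchange. Such a sequence can be found in polynomial time.*

*Proof.* Give each tight edge a weight equal to the number of sets in $\mathcal L$ containing both its ends. A spanning tree of the tight graph has weight at most $\sum_{S\in\mathcal L}(|S|-1)$, with equality exactly when it is compatible. So the compatible trees are the maximum-weight spanning trees of the tight graph. These form the bases of a matroid, and basis exchange gives the sequence. ∎

**Fact C.** *Every compatible tree $F$ contains a $\lambda$-good subtree, which can be found in polynomial time.*

*Proof.* Call a set *saturated* if it has final slack zero and is either a singleton or a member of $\mathcal L$. Saturated sets avoid $G$.

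Start with $T=F$. While exactly one edge of $T$ leaves some saturated set, delete that set's vertices from $T$. The result is a tree containing $G$. The maximal deleted sets partition $X\setminus T$ and have slack zero. Thus
$$\lambda\pi(X\setminus T)\le2\sum_{S\cap T=\emptyset}y_S. \tag{11}$$

Consider a step of positive duration in the greedy run. Partition each inactive component into the maximal members of $\mathcal L$ that it contains and the remaining singletons. Their slacks are nonnegative and sum to zero, so all these parts are saturated. Together with the active components, they partition $X$ into sets that are connected in $F$.

Each part meets $T$ in a connected or empty set. Contracting these intersections turns $T$ into a tree. Every inactive part meeting $T$ has degree at least two in this tree. Degree one is excluded by the pruning, and degree zero is excluded because the part avoids $G$.

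If $m$ active parts meet $T$, their degrees therefore sum to at most $2m-2$. Integrating over time and using tightness gives
$$c(T)\le2\sum_{S\cap T\ne\emptyset}y_S-2\tau. \tag{12}$$

Now consider $P$. If a set $S$ meets $P$, then the number of edges of $P$ leaving $S$, plus the number of ends of $P$ in $S$, is at least two. (A one-point path has two equal ends.) Each end lies in sets of total $y$-value at most $\tau$. Hence
$$c(P)\ge2\sum_{S\cap P\ne\emptyset}y_S-2\tau .$$
The maximal sets of $\mathcal L$ that avoid $P$ are disjoint and have nonnegative slack. So
$$\lambda\pi(X\setminus P)\ge2\sum_{S\cap P=\emptyset}y_S .$$
Combining these two inequalities with (11) and (12),
$$c(T)+\lambda\pi(X\setminus T)\le2\sum_Sy_S-2\tau\le c(P)+\lambda\pi(X\setminus P).$$
This implies (10). ∎

### Step 3: two good trees whose union has at most one cycle

Let $F(\lambda)$ be the final tree of the greedy run, and let $T(\lambda)$ be its pruned subtree from Fact C. Call a tree *cheap* if its length is at most $L$, and *expensive* otherwise.

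By (10), $T(0)$ is cheap. Choose $\lambda_{\max}$ so that $\lambda_{\max}\pi_v>2|X|\delta$ for every point of positive prize. Since $\sum_Sy_S\le|X|\delta$, no such point lies in a saturated set. Thus $T(\lambda_{\max})$ collects all the prize. If it is cheap, we are done.

Otherwise, bisect to maintain $\lambda_1<\lambda_2$ with $T(\lambda_1)$ cheap and $T(\lambda_2)$ expensive. We next explain when to stop.

Fix the combinatorial data of a greedy run: its active sets, its added edges, and the constraint determining each duration. Each duration is then an affine function of $\lambda$. Its coefficients have polynomial bit length, because it is obtained from earlier durations by a linear equation with small integer coefficients and a division by 1 or 2.

The same data describe a valid run at another value of $\lambda$ whenever certain weak linear inequalities in $\lambda$ hold. Condition (10) for a fixed tree is also such an inequality. The roots of all the nonconstant inequalities of these two kinds have denominators at most $2^B$, for a computable, polynomially bounded $B$.

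Stop when $\lambda_2-\lambda_1<2^{-2B}$. The interval $[\lambda_1,\lambda_2]$ then contains at most one rational with denominator at most $2^B$. Let $\lambda^*$ be this rational, found by continued fractions, or let $\lambda^*=\lambda_1$ if there is none.

Any of the above inequalities that holds at $\lambda_1$ or at $\lambda_2$ also holds at $\lambda^*$. Otherwise it would have a root in the interval different from $\lambda^*$. It follows that:

- $F(\lambda_1)$ and $F(\lambda_2)$ are final trees of runs for $\lambda^*$, so by Fact A they are compatible with the same vector $y$;
- $T(\lambda_1)$ and $T(\lambda_2)$ are both $\lambda^*$-good.

Link the two spanning trees by Fact B, listing the tree twice if they coincide. Choose a $\lambda^*$-good subtree of each tree in the sequence, using $T(\lambda_1)$ and $T(\lambda_2)$ at the ends and Fact C in between.

Some two consecutive subtrees $T_1,T_2$ are cheap and expensive, respectively. Their union has at most one cycle. Also $\lambda^*>0$, because an expensive tree cannot be $0$-good.

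Choose $\alpha_1,\alpha_2\ge0$ with sum 1 and $\alpha_1c(T_1)+\alpha_2c(T_2)=L$. Averaging (10) gives
$$\alpha_1\pi(T_1)+\alpha_2\pi(T_2)\ge\pi(P). \tag{13}$$

### Step 4: interpolation

Let $C$ be the forest formed by the common vertices and common edges of $T_1$ and $T_2$. It contains $G$. Its number of components is
$$|V(C)|-|E(C)|=2-\big(|V(T_1\cup T_2)|-|E(T_1\cup T_2)|\big)\le2 .$$

For $i=1,2$, contract $V(C)$ in $T_i$ to a root of prize zero. Let $T_i'$ be a spanning tree of the result. Then
$$c(T_i')\le c(T_i)-c(C),\qquad\pi(T_i')=\pi(T_i)-\pi(C).$$
The non-root vertices of $T_1'$ and $T_2'$ are disjoint. Put $b_i=\alpha_ic(T_i')$, so that $c(C)+b_1+b_2\le L$.

Let $s=\eta L/8$. Every edge of these trees has length at most $2\delta\le s$.

Partition the edges of $T_i'$ into connected pieces of length less than $2s$, all but at most one of length at least $s$. To do this, take a deepest vertex whose subtree has length at least $s$. Each of its child branches has length less than $2s$. Remove an inclusion-minimal set of these branches with total length at least $s$, and repeat. Whatever remains is the last piece.

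Assign the prize of each non-root vertex to one piece containing it. Take pieces in decreasing order of prize per unit length until their total length is at least $b_i$. The selected pieces

- have total length at most $b_i+2s$;
- have total prize at least $\alpha_i\pi(T_i')$;
- number at most $b_i/s+2$.

Undo the contractions and add the selected edges of both trees to $C$. The resulting graph contains $G$ and has length at most $L+4s$. By (13), its prize is at least $\pi(P)$. Each piece adds at most one component, so there are at most $L/s+6$ components.

By (9), we can connect these components with at most $L/s+5\le13/\eta$ edges of length at most $\delta$. A spanning tree of the result has prize at least $\pi(P)$ and length at most
$$L+\frac{\eta L}{2}+\frac{13}{\eta}\cdot\frac{\eta^2L}{26}=(1+\eta)L .$$
This proves Lemma 2 and completes the proof of Theorem 1. ∎
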